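\documentclass[12pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{claim}{Claim}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\LL}{\mathcal{L}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title{\Large Invariance and Strategic Stability in Learning Models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Patient Bayesian learning can select different equilibria in strategically equivalent games. For every finite game, we determine how far this dependence goes and which predictions are immune to it. We consider all extensive forms that embed the game, and let agents learn about chance moves as well as about their opponents. A closed semi-algebraic set of strategy profiles is the set of learning outcomes of some embedding if and only if it consists of Nash equilibria and meets every component of equilibria with nonzero index. A single embedding works for all regular priors. The minimal predictions of learning that hold in every embedding are therefore exactly the components with nonzero index. In generic extensive-form games, learning and invariance together imply strategic stability.
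\end{abstract}

\noindent\textbf{Keywords:} learning in games, equilibrium refinements, invariance, fixed-point index, strategic stability

\section{Introduction}

The steady-state learning model of Fudenberg and Levine (1993) derives equilibrium from the experience of long-lived, patient Bayesian agents. The theory of strategic stability of Kohlberg and Mertens (1986) starts instead from properties that a solution should have, among them invariance to how the game is presented. Clark, Fudenberg, and He (2022) show that the two approaches disagree. The \emph{patiently stable} profiles that emerge from learning can violate forward induction, and they can differ between two games with the same normal form. This raises two questions. How much can the predictions of learning vary across equivalent games? And which predictions hold in all of them?

We answer both questions for all finite games, with any number of players and no genericity assumption. Our notion of equivalence is the \emph{embedding} of Govindan and Wilson (2012), which adds outside players and redundant strategies while preserving the original players' feasible strategies and expected payoffs. Call a component of Nash equilibria \emph{essential} if its fixed-point index is nonzero. Theorem \ref{thm:survive} says that in every embedding, and under every regular prior, the learning outcomes are Nash equilibria and include a point of each essential component. Theorem \ref{thm:converse}, our main result, says that there are no further restrictions. Every closed semi-algebraic set with these two properties is exactly the set of learning outcomes of some embedding, under all regular priors at once.

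It follows that a set of profiles contains a learning outcome of every embedding if and only if it contains a whole essential component. Essential components contain stable sets in the sense of Mertens (1989). Thus learning need not support forward induction in any one game, but its invariant predictions do.

The proof of Theorem \ref{thm:converse} rests on incomplete learning. A Bayesian may abandon a risky action after bad luck (Rothschild, 1974), so learners tend to settle on safe actions, which Denrell and March (2001) call the hot stove effect. We show that this effect can be compounded. If an action comes bundled with many fair bets that are also available without it, the share of agents who adopt it falls below any prescribed power of its small payoff advantage. Mean-zero noise can therefore make agents follow advice that is only nearly optimal. For this we need agents to be initially uncertain about the odds of chance moves, as Fudenberg and He (2026a,b) allow.

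Earlier characterizations of learning outcomes concern particular classes of games. Fudenberg and Levine (2006) and Li and Pan (2026) study games of perfect information in which no one moves twice. Fudenberg and He (2018) study signaling games. Fudenberg and He (2026b) treat both classes when planning horizons are comparable to lifetimes, and find that in generic signaling games Mertens stability is sufficient, but not necessary, for an outcome to arise. For general games, Fudenberg and He (2026a) prove a uniform regret bound and deduce convergence to Nash equilibrium. Theorem \ref{thm:survive} combines a bound of this kind with a standard index argument.

Essential components have been characterized before without reference to learning. O'Neill (1953) uses perturbations of maps, and Govindan and Wilson (2005) and Govindan, Laraki, and Pahl (2023) use perturbations of payoffs in equivalent games. Our embedding is a single fixed game in which no expected payoff is perturbed. Govindan and Wilson (2012, 2025) show that in generic games backward induction and invariance lead to Mertens stability, and the later paper obtains essential components from stronger invariance axioms. We borrow their idea of using outside players to pose a fixed-point problem. With learning in place of backward induction, their weakest notion of embedding already yields essential components, in every finite game. We also use the fact, due to Levy (2016), that outside players can compute semi-algebraic functions in equilibrium; see also Vigeral and Viossat (2016).

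\section{Informal Overview of the Model}

Each player role is filled by a large population of agents, who are matched at random each period and see the terminal node of their own match. Agents do not know how the other populations play, and may not know the odds of chance moves. They treat both as constant, learn by Bayes' rule, and experiment optimally. Departing agents are replaced by inexperienced ones. In a steady state, the behavior that agents learn about is the behavior that their learning produces. A profile is patiently stable if it is a limit of steady states as first lifetimes and then patience become large.

We fix a normal-form game $G$ and vary the extensive form $\Gamma$ in which it is embedded. Each patiently stable profile of $\Gamma$ induces a profile of $G$, which we call a \emph{learning outcome}. Section \ref{sec:model} gives the definitions.

\section{Examples}

\subsection{Forward Induction}

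The game on the left below is from Clark, Fudenberg, and He (2022). Forward induction selects $(\textbf{In2},\textbf{L})$. They show that $(\textbf{Out},\textbf{R})$ is nevertheless patiently stable, because the dominated strategy \textbf{In1} is a cheap way to experiment.

\begin{center}
\begin{tabular}{|c|c|c|}\hline
 & \textbf{L} & \textbf{R}\\\hline
\textbf{Out} & $0,0$ & $0,0$\\\hline
\textbf{In1} & $-1,-1$ & $-1,1$\\\hline
\textbf{In2} & $2,1$ & $-5,-1$\\\hline
\end{tabular}
\qquad\qquad
\begin{tabular}{|c|c|c|}\hline
 & \textbf{A} & \textbf{B}\\\hline
\textbf{A} & $2,2$ & $0,0$\\\hline
\textbf{B} & $0,0$ & $1,1$\\\hline
\end{tabular}
\end{center}

The two equilibria differ once the presentation of the game is allowed to vary.

\begin{claim}\label{cl:fi}
In the game on the left, $(\textbf{In2},\textbf{L})$ is a learning outcome of every embedding under every regular prior. In some embedding it is the only learning outcome under every regular prior.
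\end{claim}

\subsection{Equilibria That Learning Cannot Eliminate}

In the game on the right, $(\textbf{A},\textbf{A})$ is both payoff dominant and risk dominant. No presentation of the game selects it.

\begin{claim}\label{cl:coord}
All three Nash equilibria of the game on the right are learning outcomes of every embedding under every regular prior.
\end{claim}

Both claims follow from the general results in Sections \ref{sec:survive} and \ref{sec:converse}.

\section{The Learning Model}\label{sec:model}

Let $\Gamma$ be a finite extensive-form game with perfect recall, and let $\Pi$ be its set of mixed strategy profiles. Nature's moves, if any, have strictly positive probabilities and are grouped into information sets that no path crosses twice. The \emph{sources} of player $i$ are the other players' information sets and those information sets of Nature whose probabilities $i$ does not know. A parameter $\theta=(\theta_h)$ lists a distribution over moves at each source $h$. By Kuhn's theorem, each $\pi\in\Pi$ confronts $i$ with some true parameter $\theta^*$.

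\begin{definition}
A prior over $\theta$ is \textbf{regular} if, relative to some product of Dirichlet distributions, it has a density $\lambda$ that is Lipschitz and bounded away from zero. A profile $g$ of priors is regular if each player's prior is.
\end{definition}

This covers independent Dirichlet priors and all smooth densities that are positive on the closed parameter space, so beliefs may be correlated across sources.\footnote{Apart from the Lipschitz condition, this is Assumption 1 of Fudenberg and He (2026a). They show that full support alone does not guarantee Nash equilibrium.}

An agent survives each period with probability $\gamma<1$ and has discount factor $\delta<1$. She observes the terminal node of each of her matches. Her policy maps her history to a distribution over pure strategies, and after every history it maximizes her expected payoff with discount factor $\beta=\delta\gamma$. Ties may be broken in any way. Given an optimal policy for each role, the \emph{aggregate response} $R:\Pi\to\Pi$ is
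\[
R_i(\pi)(s)=(1-\gamma)\sum_{n\ge0}\gamma^n\,\Prob_\pi[\text{an agent in role $i$ plays $s$ at age $n$}].
\]
Each probability is a polynomial in $\pi$, so $R$ is continuous. A \emph{steady state} is a fixed point of $R$ for some choice of optimal policies.

\begin{definition}
A profile $\pi$ is \textbf{patiently stable} under $g$ if $\pi=\lim_j\lim_k\pi_{j,k}$, where $\pi_{j,k}$ is a steady state for $(g,\delta_j,\gamma_{j,k})$, $\delta_j\to1$, and $\gamma_{j,k}\to1$ as $k\to\infty$ for each $j$.
\end{definition}

Now fix a finite normal-form game $G$, with pure strategy sets $S_i$, mixed profiles $\Sigma=\times_i\Sigma_i$, and payoffs $u_i$.

\begin{definition}
$\Gamma$ \textbf{embeds} $G$ if its players are the players of $G$ (the insiders) and possibly others (the outsiders), and there is a map $\varphi=(\varphi_i):\Pi\to\Sigma$ such that, for each insider $i$:
\begin{enumerate}
\item $\varphi_i$ is a multilinear function of the strategies of $i$ and the outsiders;
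\item for each $s_i\in S_i$, some pure strategy of $i$ in $\Gamma$ gives $\varphi_i=s_i$ whatever the outsiders do;
\item $i$'s expected payoff at $\pi$, under Nature's true probabilities, is $u_i(\varphi(\pi))$.
\end{enumerate}
The set of \textbf{learning outcomes} is $\LL(\Gamma,g)=\{\varphi(\pi):\pi\text{ is patiently stable under }g\}$.
\end{definition}

Any extensive form whose normal form or reduced normal form is $G$ embeds $G$. In an embedding, an insider who knew the strategies of Nature and the other players would face the same decision problem as in $G$.

Finally we recall the index. The \emph{loss} from playing $y\in\Sigma$ against $\sigma\in\Sigma$ is
\[
\ell_i(y_i,\sigma)=\max_{s\in S_i}u_i(s,\sigma_{-i})-u_i(y_i,\sigma_{-i}),\qquad \ell(y,\sigma)=\max_i\ell_i(y_i,\sigma).
\]
It is convex in $y$. A continuous $h:\Sigma\to\Sigma$ is a \emph{$t$-best-reply map} if $\ell(h(\sigma),\sigma)\le t$ for all $\sigma$. For example, fix $M>\max_i|S_i|$ and let
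\begin{equation}\label{eq:h}
h_t(\sigma)_i(s)\ \text{ be proportional to }\ \big(\ell_i(s,\sigma)+t/M\big)^{-1}.
\end{equation}
Then $h_t(\sigma)$ is completely mixed and $\ell(h_t(\sigma),\sigma)<t$.

Suppose $U$ is open in $\Sigma$ and has no equilibrium on its boundary. For small $t$, no $t$-best-reply map has a fixed point on that boundary, and any two are linearly homotopic through such maps. They therefore have the same fixed-point index on $U$, which is that of the best-reply correspondence. The \emph{index} of a connected component of equilibria is this number for a neighborhood whose closure contains no other equilibria, and the component is \emph{essential} if its index is nonzero. There are finitely many components, and their indices sum to one.\footnote{See McLennan (2018) for the index and its additivity, homotopy, and commutativity properties.}

\section{Patient Stability and Essential Components}\label{sec:survive}

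Our first result gives two restrictions that hold however the game is presented.

\begin{theorem}\label{thm:survive}
For every embedding $\Gamma$ of $G$ and every regular $g$, the set $\LL(\Gamma,g)$ consists of Nash equilibria of $G$ and meets every essential component.
\end{theorem}

The reason is that the aggregate response of patient, long-lived agents is a continuous approximate best reply at every profile, so it inherits the index of the best-reply correspondence. The proof, in Appendix \ref{app:survive}, works for every choice of optimal policies.\footnote{Theorem 1 of Fudenberg and He (2026a) shows that the loss of the aggregate response vanishes uniformly as $\delta\gamma\to1$. Using it in place of Lemma \ref{lem:uniform}, the same proof gives steady states approaching each essential component along any sequence $(\delta,\gamma)\to(1,1)$.}

\section{Invariance and the Range of Learning Outcomes}\label{sec:converse}

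\subsection{The Characterization}

A set is \emph{semi-algebraic} if it is a finite union of sets defined by finitely many polynomial equalities and inequalities, and a map is semi-algebraic if its graph is. Finite sets and components of equilibria are semi-algebraic.

\begin{theorem}\label{thm:converse}
Let $G$ be any finite game, and let $E$ be a closed semi-algebraic set of Nash equilibria of $G$ that meets every essential component. There is an embedding $\Gamma$ of $G$ such that $\LL(\Gamma,g)=E$ for every regular $g$.
\end{theorem}

Together the two theorems identify the invariant predictions of learning.

\begin{corollary}\label{cor:inv}
For any $X\subseteq\Sigma$, the following are equivalent:
\begin{enumerate}
\item[(a)] $X$ contains an essential component;
\item[(b)] in every embedding, $X$ contains a learning outcome under every regular prior;
\item[(c)] in every embedding, $X$ contains a learning outcome under some regular prior.
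\end{enumerate}
\end{corollary}

An extensive-form game with generic payoffs has finitely many equilibrium distributions over terminal nodes (Kreps and Wilson, 1982), so each component induces just one. Call a distribution essential if an essential component induces it.

\begin{corollary}\label{cor:generic}
Let $G$ be the normal form of an extensive-form game with finitely many equilibrium distributions. A set of distributions is induced by $\LL(\Gamma,g)$ for some embedding $\Gamma$ and regular $g$ if and only if it contains only equilibrium distributions and contains all the essential ones. The distributions that arise in every embedding are exactly the essential ones, and each is induced by a Mertens-stable set.
\end{corollary}

The classical refinements also have exact learning foundations in suitable environments.

\begin{corollary}\label{cor:proper}
Every finite game has an embedding whose learning outcomes, under every regular prior, are exactly its proper equilibria. The same is true of its normal-form perfect equilibria, and of its Nash equilibria.
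\end{corollary}

\subsection{Delegation and Fair Coins}

The embedding in Theorem \ref{thm:converse} is a \emph{delegation game}. First all players move simultaneously. Then Nature tosses the coins they have called for. Each coin pays $+1$ or $-1$, and is one information set of Nature whose probabilities the agents do not know. The players are as follows.

\begin{itemize}
\item Each insider $i$ has $K$ fair coins and an outside \emph{adviser}, who chooses an element of $S_i$. The insider can \emph{act alone}, choosing an element of $S_i$ herself and tossing all $K$ coins. Or she can \emph{delegate}, in which case her adviser's choice is played for her and she tosses any subset of her coins that she likes. She receives $u_i$ at the profile that is played, plus the proceeds of her tosses.
\item One outsider, the \emph{clock}, chooses between \textbf{Stop}, which pays $0$, and \textbf{Go}, which pays the toss of a coin that shows $+1$ with probability $3/4$.
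\item There are finitely many other outsiders. They and the advisers toss no coins, and their payoffs depend only on the players' moves.
\end{itemize}

Let $\rho_i$ be the mixed strategy of $i$'s adviser, let $x_i(s)$ be the probability that $i$ acts alone and plays $s$, and let $d_i$ be the probability that she delegates. Because her coins are fair, the game embeds $G$ with
\begin{equation}\label{eq:phi}
\varphi_i(\pi)=x_i+d_i\rho_i.
\end{equation}

\begin{proposition}\label{prop:delegate}
For each $p\ge1$ there is a $K$, depending only on $p$ and $G$, with the following property. Fix a delegation game with $K$ coins per insider and a regular prior. If $\delta$ is close enough to $1$, then for all $\gamma$, all optimal policies, all $0<\epsilon\le2(1-\delta)^5$, and all $\pi$ with $\ell_i(\rho_i,\varphi(\pi))\le\epsilon$, the probability that $R_i(\pi)$ assigns to acting alone is at most
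\[
\epsilon^p+(1-\gamma)\epsilon^{-2}.
\]
\end{proposition}

The intuition is as follows. After $m$ tosses, an agent's estimate of a coin's value has an error of order $m^{-1/2}$. Until $m$ reaches $\epsilon^{-2}$, this error is larger than her gain from acting alone. So each time $m$ quadruples there is a chance that she gives up the coin for good, and she keeps it with probability at most a small power of $\epsilon$. Good news about one coin cannot make up for bad news about another, since by delegating she can keep the good coin and drop the bad one. She continues to act alone only if all $K$ coins survive, which multiplies the exponent by $K$. Appendix \ref{app:delegate} gives the proof.

\subsection{Choosing the Advice}

The rest of the argument, in Appendix \ref{app:converse}, determines what the advisers recommend. Since $E$ meets every essential component, there is a family of $t$-best-reply maps whose fixed points all lie near $E$. The family can be chosen semi-algebraic, so it moves every point far from $E$ by at least some fixed power $t^b$.

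The clock supplies the value of $t$. The share of clock agents who mistakenly give up on \textbf{Go} is positive at each $\delta$ and vanishes as $\delta\to1$. The other outsiders learn this share and the insiders' play, and their best replies lead the advisers to recommend the value of the map. By Proposition \ref{prop:delegate} with $p=b+1$, too few insiders act alone to offset a displacement of $t^b$. Hence there are no steady states far from $E$.

\section{Conclusion}

Across the embeddings of a finite game, learning imposes two restrictions: its outcomes are Nash equilibria, and they meet every essential component. Any further prediction depends on details that the normal form omits. This shows the full extent of the failures of invariance found by Clark, Fudenberg, and He (2022). It also gives a learning interpretation to a classical object of the refinement literature, as essential components are the smallest sets that no change of presentation can eliminate.

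The embeddings in Theorem \ref{thm:converse} are large, and serve as tests of invariance and not as descriptions of actual institutions. The proof uses uncertainty about chance moves, and it takes lifetimes to infinity before patience. Theorem \ref{thm:survive} needs neither feature. We have not determined the invariant predictions when all chance probabilities are known, or when lifetimes are comparable to planning horizons.

\section*{References}
{\small
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=0pt}
\item Bochnak, J., M. Coste, and M.-F. Roy (1998). \emph{Real Algebraic Geometry}. Springer.
\item Clark, D., D. Fudenberg, and K. He (2022). ``Observability, Dominance, and Induction in Learning Models.'' arXiv:2201.00776.
\item Demichelis, S. and K. Ritzberger (2003). ``From Evolutionary to Strategic Stability.'' \emph{Journal of Economic Theory} 113, 51--75.
\item Denrell, J. and J. G. March (2001). ``Adaptation as Information Restriction: The Hot Stove Effect.'' \emph{Organization Science} 12, 523--538.
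\item Fudenberg, D. and K. He (2018). ``Learning and Type Compatibility in Signaling Games.'' \emph{Econometrica} 86, 1215--1255.
\item Fudenberg, D. and K. He (2026a). ``Patient Learning in Endogenous Environments.'' arXiv:2611.37896.
\item Fudenberg, D. and K. He (2026b). ``Off-Path Experimentation and Equilibrium Selection.'' arXiv:2612.39646.
\item Fudenberg, D. and D. K. Levine (1993). ``Steady State Learning and Nash Equilibrium.'' \emph{Econometrica} 61, 547--573.
\item Fudenberg, D. and D. K. Levine (2006). ``Superstition and Rational Learning.'' \emph{American Economic Review} 96, 630--651.
\item Govindan, S., R. Laraki, and L. Pahl (2023). ``O'Neill's Theorem for Games.'' arXiv:2312.03392.
\item Govindan, S. and R. Wilson (2005). ``Essential Equilibria.'' \emph{Proceedings of the National Academy of Sciences} 102, 15706--15711.
\item Govindan, S. and R. Wilson (2012). ``Axiomatic Equilibrium Selection for Generic Two-Player Games.'' \emph{Econometrica} 80, 1639--1699.
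\item Govindan, S. and R. Wilson (2025). ``Axiomatic Equilibrium Selection in Generic Extensive-Form Games.'' arXiv:2504.16908.
\item Hirsch, M. W. (1976). \emph{Differential Topology}. Springer.
\item Kohlberg, E. and J.-F. Mertens (1986). ``On the Strategic Stability of Equilibria.'' \emph{Econometrica} 54, 1003--1037.
\item Kreps, D. M. and R. Wilson (1982). ``Sequential Equilibria.'' \emph{Econometrica} 50, 863--894.
\item Levy, Y. J. (2016). ``Projections and Functions of Nash Equilibria.'' \emph{International Journal of Game Theory} 45, 435--459.
\item Li, Z. and M. Pan (2026). ``Rational Learning One Step Off the Path.'' arXiv:2608.05380.
\item McLennan, A. (2018). \emph{Advanced Fixed Point Theory for Economics}. Springer.
\item Mertens, J.-F. (1989). ``Stable Equilibria---A Reformulation, Part I.'' \emph{Mathematics of Operations Research} 14, 575--625.
\item O'Neill, B. (1953). ``Essential Sets and Fixed Points.'' \emph{American Journal of Mathematics} 75, 497--509.
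\item Rothschild, M. (1974). ``A Two-Armed Bandit Theory of Market Pricing.'' \emph{Journal of Economic Theory} 9, 185--202.
\item Vigeral, G. and Y. Viossat (2016). ``Semi-algebraic Sets and Equilibria of Binary Games.'' \emph{Operations Research Letters} 44, 19--24.
\end{list}}

\appendix
\section{Omitted Proofs}

\subsection{Preliminaries}

Throughout, $|\cdot|$ is the Euclidean norm. The letter $C$ denotes constants that may depend on $\Gamma$ and the prior, but not on $\delta$, $\gamma$, $\pi$, the policy, or the history.

We generate an agent's observations from independent \emph{streams}, one for each source $h$. The stream for $h$ is i.i.d.\ with distribution $\theta^*_h$, and her $m$th visit to $h$ reveals its $m$th entry.

The likelihood of a history factors across sources. So her posterior is $\mu=\lambda\nu/\E_\nu\lambda$, where $\nu$ is the product of the updated Dirichlet distributions. In particular, $\nu/C\le\mu\le C\nu$. After $m\ge1$ visits to $h$, the $\nu$-mean of $\theta_h$ is within $C/m$ of the empirical distribution, and its total variance is at most $1/m$. Let $a_h(m)$ be the value of $\E_\nu|\theta_h-\theta_h^*|$ after $m$ visits. It depends only on the stream for $h$, and
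\begin{equation}\label{eq:conc}
\E\,a_h(m)\le C(m+1)^{-1/2}.
\end{equation}

We also use a covariance bound. Suppose $F$ depends only on a set $B$ of sources, each visited at least $m\ge1$ times, and that $F$ and $F'$ have Lipschitz constants $c$ and $c'$ in the coordinates in $B$. Draw $\theta$ from $\nu$, and obtain $\theta'$ by independently redrawing the coordinates in $B$. Then
\begin{equation}\label{eq:cov}
|\Cov_\nu(F,F')|=\tfrac12\big|\E[(F(\theta)-F(\theta'))(F'(\theta)-F'(\theta'))]\big|\le cc'|B|/m.
\end{equation}
Since $\E_\mu F-\E_\nu F=\Cov_\nu(F,\lambda)/\E_\nu\lambda$, this gives
\begin{equation}\label{eq:mean}
|\E_\mu F-\E_\nu F|\le Cc/m.
\end{equation}

For a given role in $\Gamma$, let $u(s,\theta)$ be the expected payoff of $s$ under $\theta$, and let $\Lambda(s,\theta)=\max_{s'}u(s',\theta)-u(s,\theta)$. Write $s_n$ and $\mu_n$ for the agent's strategy and posterior at age $n$. The next two lemmas follow the approach of Fudenberg and Levine (1993).

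\begin{lemma}\label{lem:subj}
Under any optimal policy and any true parameter,
\[
(1-\gamma)\sum_n\gamma^n\,\E\big[\E_{\mu_n}\Lambda(s_n,\theta)\big]\le C\Big((1-\beta)^{1/3}+\frac{(1-\gamma)^{1/2}}{1-\beta}\Big).
\]
\end{lemma}

\begin{proof}
Let $V(\mu)$ be the optimal normalized discounted payoff at belief $\mu$. The agent can try each strategy $m$ times and then keep the one with the highest sample mean. Relative to full information this loses at most $C((1-\beta)m+m^{-1/2})$. Taking $m=\lceil(1-\beta)^{-2/3}\rceil$ gives
\[
V(\mu)\ge\E_\mu\max_su(s,\theta)-C(1-\beta)^{1/3}.
\]

Let $s$ be optimal at $\mu$, let $q(z|\theta)$ be the probability that $s$ leads to terminal node $z$, and let $W_z(\theta)$ be the normalized payoff of the optimal continuation policy after $z$. Then
\[
V(\mu)=(1-\beta)\E_\mu u(s,\theta)+\beta\,\E_\mu\sum_zq(z|\theta)W_z(\theta).
\]
Each continuation policy is feasible today, so $\E_\mu\sum_zq(z|\theta^*)W_z(\theta)\le V(\mu)$. Coupling play under $\theta$ and $\theta^*$ until the first difference shows that $\sum_z|q(z|\theta)-q(z|\theta^*)|\le C\sum_hp_h(s)|\theta_h-\theta_h^*|$, where $p_h(s)$ is the true probability that $s$ reaches $h$. Hence
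\[
V(\mu)-\E_\mu u(s,\theta)\le\frac{C}{1-\beta}\sum_hp_h(s)\,a_h(m_h),
\]
where $m_h$ counts past visits to $h$.

In expectation we may replace $p_h(s_n)$ by the indicator of a visit to $h$ at age $n$. Visit number $m+1$ occurs at age $m$ or later. So by \eqref{eq:conc},
\[
\E\sum_n\gamma^np_h(s_n)a_h(m_h)\le\sum_m\gamma^m\,\E\,a_h(m)\le C(1-\gamma)^{-1/2}.
\]
Combining these bounds proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{thm:survive}}\label{app:survive}

\begin{lemma}\label{lem:uniform}
For every $\epsilon>0$, if $\delta$ is close enough to $1$ and $\gamma$ is close enough to $1$ given $\delta$, then $R_i(\pi)$ is an $\epsilon$-best reply to $\pi$ for all $i$, all $\pi$, and all optimal policies.
\end{lemma}

\begin{proof}
Fix $r>0$. By Hoeffding's inequality there is an $m_0$, independent of $\theta^*$, such that with probability at least $1-r$ every stream's empirical distribution stays within $r/2$ of the truth at all sample sizes above $m_0$. Take $m_0$ large enough that, on this event, $\nu(|\theta_h-\theta_h^*|\le r)\ge1/2$ whenever $m_h>m_0$. If $m_h\le m_0$, the marginal of $\nu$ is one of finitely many Dirichlet distributions, and their masses on balls of radius $r$ centered in the simplex have a positive lower bound.

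On this event, then, every $\mu_n$ gives probability at least some $\eta(r)>0$ to all coordinates being within $r$ of the truth. Therefore $\Lambda(s_n,\theta^*)\le Cr+\E_{\mu_n}\Lambda(s_n,\theta)/\eta(r)$. The loss of $R_i(\pi)$ is thus at most $Cr$ plus $1/\eta(r)$ times the bound in Lemma \ref{lem:subj}. Choose $r$, then $\delta$, then $\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:survive}]
Write $\pi_O$ for the outsiders' strategies. By the definition of an embedding, the loss of insider $i$'s strategy $y_i$ against $\pi$ in $\Gamma$ equals $\ell_i(\varphi_i(y_i,\pi_O),\varphi(\pi))$. Lemma \ref{lem:uniform} therefore shows that learning outcomes are Nash equilibria of $G$.

Let $U$ be an open neighborhood of an essential component such that $\overline U$ contains no other equilibria. Choose $\epsilon$ with $\ell(\sigma,\sigma)>\epsilon$ on the boundary of $U$, and take $\delta$ and $\gamma$ as in Lemma \ref{lem:uniform}. Define $\psi:\Sigma\to\Pi$ by giving the outsiders fixed strategies and replacing each $s_i$ with a strategy that always induces it. Then $\varphi\circ\psi$ is the identity.

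At every $\pi$, both $R$ and $\psi\circ h_\epsilon\circ\varphi$ give each insider an $\epsilon$-best reply, and so do their convex combinations. Every fixed point $\pi$ of this homotopy satisfies $\ell(\varphi(\pi),\varphi(\pi))\le\epsilon$, so none is on the boundary of $\varphi^{-1}(U)$. The two maps thus have the same index on $\varphi^{-1}(U)$. By commutativity this equals the index of $\varphi\circ\psi\circ h_\epsilon=h_\epsilon$ on $U$, which is nonzero. So there is a steady state in $\varphi^{-1}(U)$.

Taking convergent subsequences, first as $\gamma\to1$ and then as $\delta\to1$, gives a learning outcome in $\overline U$. It is an equilibrium, so it lies in the component.
\end{proof}

\subsection{Proof of Proposition \ref{prop:delegate}}\label{app:delegate}

\emph{Step 1: A bound on sampling errors.} Let $X_1,X_2,\ldots$ be i.i.d.\ with mean zero and $|X_n|\le1$, and put
\[
Y_j=2^j\sup_{n\ge4^j}\frac{|X_1+\dots+X_n|}{n}.
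\]
We show that there is a universal constant $C_0$ such that, for any set $\mathcal J$ of $J$ nonnegative integers and any $x>0$,
\begin{equation}\label{eq:scales}
\Prob\Big[\sum_{j\in\mathcal J}Y_j>(C_0+x)J\Big]\le e^{-xJ}.
\end{equation}

For $r\ge0$, let block $r$ consist of the integers in $(4^{r-1},4^r]$, and let $\xi_r$ be $2^{-r}$ times the largest absolute partial sum of the $X_n$ in that block. The $\xi_r$ are independent, and Hoeffding's maximal inequality gives $\Prob[\xi_r>y]\le2e^{-y^2/2}$. So $\E e^{12\xi_r}\le e^{C_0}$ for a universal $C_0$.

If $n\ge4^j$ lies in block $l$, then $l\ge j$ and $|X_1+\dots+X_n|/n\le4^{1-l}\sum_{r\le l}2^r\xi_r$. Hence $Y_j\le4\sum_r2^{-|j-r|}\xi_r$. It follows that $\sum_{j\in\mathcal J}Y_j\le\sum_rc_r\xi_r$ with $0\le c_r\le12$ and $\sum_rc_r\le12J$. Independence and Jensen's inequality give $\E\exp(\sum_rc_r\xi_r)\le e^{C_0J}$, and \eqref{eq:scales} follows from Markov's inequality.

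\medskip
\emph{Step 2: A necessary condition for tossing a coin.} Leaving coins aside, the gain from playing $s$ instead of delegating is
\[
F_s(\theta)=u_i(s,\varphi_{-i})-u_i(\rho_i,\varphi_{-i}).
\]
By \eqref{eq:phi}, this is a polynomial in the other insiders' probabilities $x_{i'}(\cdot)$ and $d_{i'}$ and in the advisers' probabilities. Let $D$ be the number of these variables, and let $L$ be a Lipschitz constant of all the $F_s$ on $[0,1]^D$ in the sum norm. Both can be chosen to depend only on $G$. Each variable is the probability of an event that $i$ observes in every period, whatever she does. Let $e_n$ be the sum of the absolute errors of the $D$ empirical frequencies at age $n$.

Since $F_s$ is affine in each source, $\E_\nu F_s$ is its value at the $\nu$-mean of $\theta$. By hypothesis $F_s(\theta^*)\le\epsilon$. So \eqref{eq:mean} gives
\begin{equation}\label{eq:gain}
\E_\mu F_s\le\epsilon+Le_n+C/n.
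\end{equation}

Consider a coin of $i$ that has been tossed $m\ge1$ times by age $n\ge m$, with total proceeds $T_m$. We claim that if an optimal action tosses it again, then
\begin{equation}\label{eq:toss}
0\le\frac{T_m}{m}+\epsilon+Le_n+\frac{C}{(1-\delta)^2m}.
\end{equation}

Let $\omega$ be the coordinate of $\theta$ giving this coin's probability of $+1$, and let $\bar\omega=\E_\nu\omega$. Compare the optimal policy with the following alternative. Today the agent delegates, and tosses the same coins as before except for this one. She privately simulates the missing toss, using probability $\bar\omega$. From then on she follows the optimal policy as though she had taken the optimal action and the simulated toss had been real.

By \eqref{eq:mean} and \eqref{eq:gain}, the optimal action's advantage in current expected payoff is at most $T_m/m+\epsilon+Le_n+C/m$.

Given $\theta$, all of today's other observations have the same distribution under the two policies, and are independent of the real or simulated toss. Let $W_\pm(\theta)$ be the expected discounted sum of future payoffs when that toss is recorded as $\pm1$. These functions are bounded by $C/(1-\delta)$. Changing $\omega$ to $\omega'$ changes the distribution of the next $k$ periods by at most $k|\omega-\omega'|$ in total variation, so they have Lipschitz constant $C/(1-\delta)^2$ in $\omega$. By \eqref{eq:cov}, the optimal policy's advantage in future payoff is
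\[
\E_\mu[(\omega-\bar\omega)(W_+-W_-)]=\frac{\Cov_\nu\big(\omega,\lambda(W_+-W_-)\big)}{\E_\nu\lambda}\le\frac{C}{(1-\delta)^2m}.
\]
The two advantages must have a nonnegative sum, which proves \eqref{eq:toss}.

\medskip
\emph{Step 3: Some coin is abandoned.} Let $\mathcal J=\{j:\epsilon^{-1}\le4^j\le\epsilon^{-2}\}$. It has $J\ge\log_4(1/\epsilon)-1$ elements. Both $J$ and $\min\mathcal J$ are large when $\delta$ is close to $1$. Let $\bar Y_j$ be the sum of the variables $Y_j$ of Step 1 over the $D$ centered indicator sequences, so that $2^je_n\le\bar Y_j$ for all $n\ge4^j$. For a given coin, let $Z_j=T_{4^j}/2^j$. This is defined from the coin's stream whether or not the agent tosses it that often.

Set $m=4^j$ in \eqref{eq:toss}, with $j\in\mathcal J$, and multiply by $2^j$. We have $2^j\epsilon\le1$, and
\[
C2^{-j}(1-\delta)^{-2}\le C\epsilon^{1/2}(1-\delta)^{-2}\le1
\]
for $\delta$ close to $1$. Consequently, if
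\begin{equation}\label{eq:drop}
Z_j<-2-L\bar Y_j\quad\text{for some }j\in\mathcal J,
\end{equation}
then the agent tosses this coin at most $4^j\le\epsilon^{-2}$ times, however long she lives.

Let $A=C_0+2p$. By \eqref{eq:scales}, with probability at least $1-De^{-2pJ}$ we have $\sum_{j\in\mathcal J}\bar Y_j\le DAJ$, so that $\bar Y_j>4DA$ for at most $J/4$ indices in $\mathcal J$. Condition on a realization of the other players' moves with this property. The $K$ coin streams remain independent sequences of fair signs.

For a given coin, call $j\in\mathcal J$ a \emph{trial} if $\bar Y_j\le4DA$ and $|Z_{j-1}|\le4A$. Applying \eqref{eq:scales} to the coin's stream shows that, with probability at least $1-e^{-2pJ}$, the second inequality fails for at most $J/4$ indices. There are then at least $J/2$ trials.

Whether $j$ is a trial is determined by the first $4^{j-1}$ entries of the stream. The variable $Z_j-Z_{j-1}/2$ is independent of these entries, and converges in distribution to a centered normal with variance $3/4$. So there is a $q\in(0,1)$, depending only on $A$, $D$, and $L$, such that for all large $j$,
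\[
\Prob[Z_j-Z_{j-1}/2<-2-4LDA-2A]\ge q.
\]
At a trial, this event implies \eqref{eq:drop}. The conditional probability that \eqref{eq:drop} fails for this coin is therefore at most
\[
e^{-2pJ}+(1-q)^{J/2}\le e^{-cJ}
\]
for large $J$, where $c>0$ depends only on $p$ and $G$.

Take $K=\lceil2p/c\rceil$. By conditional independence, the overall probability that \eqref{eq:drop} fails for all $K$ coins is at most $(D+1)e^{-2pJ}$. Since $2>\ln4$, this is at most $\epsilon^p$ when $\delta$ is close to $1$.

Acting alone requires tossing every coin. So outside this event the agent acts alone at most $\epsilon^{-2}$ times. Each age has weight at most $1-\gamma$ in $R_i$, which gives the stated bound. \qed

\subsection{Proof of Theorem \ref{thm:converse}}\label{app:converse}

We need lemmas about the advice, its computation, and the clock. The facts from semi-algebraic geometry that we use are in Chapters 2 and 9 of Bochnak, Coste, and Roy (1998).

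\begin{lemma}\label{lem:map}
There are $t_0\in(0,1)$, an integer $b\ge3$, and a continuous semi-algebraic map $(t,\sigma,z)\mapsto f_t(\sigma,z)$ from $(0,t_0]\times\Sigma\times\Sigma$ to $\Sigma$ such that:
\begin{enumerate}
\item[(i)] $\ell(f_t(\sigma,z),\sigma)\le t$;
\item[(ii)] $|f_t(\sigma,z)-\sigma|\ge t^b$ whenever $\dist(\sigma,E)\ge t$;
\item[(iii)] $f_t(\sigma,z)=z$ whenever $z\in E$ and $|\sigma-z|\le t^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $\Sigma$ is not a single point. Let $\Sigma^\circ$ be its relative interior. Vector fields below take values in the linear space parallel to $\Sigma$. With $h_t$ as in \eqref{eq:h}, put $v_t(\sigma)=h_t(\sigma)-\sigma$ and
\[
\Omega_t=\{\sigma\in\Sigma^\circ:\ell(\sigma,\sigma)<t\},\quad A_t=\Sigma\setminus\Omega_t,\quad X_t=A_t\cup\{\sigma:\dist(\sigma,E)\ge t\}.
\]
The sets $A_t\subseteq X_t$ are compact, and $v_t$ has no zero on $A_t$.

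\medskip
\emph{Step 1: For each $t$, the restriction of $v_t$ to $A_t$ extends to a continuous field on $X_t$ with no zero.} We use a standard consequence of Hopf's theorem (Hirsch, 1976, Chapter 5). Suppose a continuous field on a connected open subset $W$ of Euclidean space has a compact zero set. Then it can be changed on a compact subset of $W$ so that all its zeros lie in any given open ball in $W$. If its degree is zero, it can be changed on a compact subset so that it has no zeros.

The set $\{\sigma\in\Sigma:\ell(\sigma,\sigma)<t\}$ has finitely many components $W'$, each open in $\Sigma$. Because $\Sigma$ is convex, each $W=W'\cap\Sigma^\circ$ is connected and dense in $W'$. No $h_{t'}$ with $t'\le t$ has a fixed point on the boundary of $W'$ in $\Sigma$. So, up to sign, the degree of $v_t$ on $W$ is the sum of the indices of the equilibrium components in $W'$.

If $W'$ misses $E$, it contains no essential component, and we remove the zeros in $W$. If $W'$ meets $E$, we move them into a ball in $W$ on which $\dist(\sigma,E)<t$. No zeros then remain on $X_t$.

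\medskip
\emph{Step 2: The extensions can be made continuous and semi-algebraic in $(t,\sigma)$.} Let $X$ and $A$ be the subsets of $(0,t_0]\times\Sigma$ with fibers $X_t$ and $A_t$. By Hardt's triviality theorem, for small $t_0$ the pair $(X,A)$ is semi-algebraically homeomorphic to $(0,t_0]\times(X_{t_0},A_{t_0})$, by a map that preserves $t$.

First consider $t=t_0$. Let $w_0$ be the extension from Step 1, and choose $\eta>0$ with $|w_0|>2\eta$ on $X_{t_0}$. Let $Q$ be a polynomial field within $\eta$ of $w_0-v_{t_0}$ on $X_{t_0}$, and set
\[
w_1=v_{t_0}+\Big(1-\frac{\eta}{\max\{\eta,|Q|\}}\Big)Q.
\]
This field is continuous and semi-algebraic, and equals $v_{t_0}$ on $A_{t_0}$. It is within $2\eta$ of $w_0$, so it has no zero.

Next triangulate the pair $(X_{t_0},A_{t_0})$ semi-algebraically. The usual retraction of $[0,t_0]\times X_{t_0}$ onto $(\{t_0\}\times X_{t_0})\cup([0,t_0]\times A_{t_0})$ treats the simplices outside $A_{t_0}$ in decreasing order of dimension, projecting the prism over each one radially from the point $(-1,\text{barycenter})$. It is semi-algebraic and never lowers $t$, so it restricts to $t>0$. This gives a semi-algebraic retraction of $X$ onto $A\cup(\{t_0\}\times X_{t_0})$.

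Compose this retraction with the field that equals $v$ on $A$ and $w_1$ at $t_0$. The result is a continuous semi-algebraic field $w$ on $X$ that has no zero and equals $v$ on $A$. By the semi-algebraic Tietze theorem, extend $w$ to $(0,t_0]\times\Sigma$, allowing zeros outside $X$.

\medskip
\emph{Step 3: From a field to a map.} The sets $A$ and $\{v\cdot w\le0\}$ are disjoint and closed in $(0,t_0]\times\Sigma$. Let $\chi$ be a continuous semi-algebraic function into $[0,1]$ that equals $1$ on the first and $0$ on the second. Define
\[
\mathcal K=\{(t,\sigma,y):y\in\Sigma^\circ,\ \ell(y,\sigma)<t\}.
\]
This set is open in $(0,t_0]\times\Sigma\times\operatorname{aff}\Sigma$ and convex in $y$. It contains $(t,\sigma,\sigma+\chi v)$ for all $(t,\sigma)$. Indeed, on $A$ the last coordinate is $h_t(\sigma)$, and off $A$ both $y=\sigma$ and $y=h_t(\sigma)$ give points of $\mathcal K$.

Let $\kappa>0$ be the distance from $(t,\sigma,\sigma+\chi v)$ to the relative complement of $\mathcal K$, divided by $1+|w|$. Put
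\[
f^\circ_t(\sigma)=\sigma+\chi v+\kappa w.
\]
This map is continuous and semi-algebraic. Its graph lies in $\mathcal K$, so it satisfies (i). On $X$ we have $(f^\circ_t(\sigma)-\sigma)\cdot w\ge\kappa|w|^2>0$. Hence $\min_{\sigma\in X_t}|f_t^\circ(\sigma)-\sigma|$ is a positive semi-algebraic function of $t$. Any such function exceeds some power of $t$ near zero. After reducing $t_0$, this gives (ii) for $f^\circ$, with some $b\ge3$.

Finally, let $\alpha$ be the point of $[0,1]$ nearest to $2-t^{-2}\max\{|\sigma-z|,\dist(z,E)\}$, and set
\[
f_t(\sigma,z)=(1-\alpha)f_t^\circ(\sigma)+\alpha z.
\]
Then (iii) holds. When $\alpha>0$, both $\sigma$ and $z$ are within $4t^2$ of one equilibrium in $E$. After reducing $t_0$ again, this implies $\ell(z,\sigma)\le t$ and $\dist(\sigma,E)<t$. So (i) and (ii) are preserved.
\end{proof}

The next lemma is a version of a theorem of Levy (2016). We include a short proof.

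\begin{lemma}\label{lem:compute}
In a simultaneous-move game, let $x$ be the vector of probabilities of finitely many events in the players' moves. Suppose $x$ always lies in a compact semi-algebraic set $\mathcal D$, and let $F:\mathcal D\to[0,1]$ be continuous and semi-algebraic. One can add finitely many players with actions $\{0,1\}$ so that, whenever all the added players best respond, a designated one of them plays $1$ with probability $F(x)$.
\end{lemma}

\begin{proof}
Let $T$ be a function of some players' moves. A \emph{gate} for $T$ consists of two further players: a monitor with action $m$ and payoff $m(T-o)$, and an output player with action $o$ and payoff $o(m-1/2)$. Suppose both best respond. If $\E o<\E T$ then $m=1$, so $o=1$. If $\E o>\E T$ then $m=0$, so $o=0$. Hence $\E o$ is the point of $[0,1]$ nearest to $\E T$.

Let $y$ be the probability that the designated player chooses $1$. Gates provide as many independent copies of $y$ and of the coordinates of $x$ as we like. Any polynomial $P(x,y)$ is the expectation of a function of enough copies. One more gate then gives an output $o_P$ with $\E o_P>0$ exactly when $P(x,y)>0$.

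The set $\{F(x)>y\}$ is open and semi-algebraic in $\mathcal D\times[0,1]$. By the finiteness theorem for open semi-algebraic sets, it has the form $\bigcup_j\bigcap_l\{P_{jl}>0\}$ there, for finitely many polynomials. Using distinct gates, put $T_+=\sum_j\prod_lo_{P_{jl}}$. Its expectation is positive when $F(x)>y$ and zero otherwise. Construct $T_-$ in the same way for $\{F(x)<y\}$.

Pay the designated player $T_+-T_-$ for action $1$ and zero for action $0$. If $y<F(x)$, best responding forces $y=1$, and if $y>F(x)$ it forces $y=0$. Both are contradictions.
\end{proof}

\begin{lemma}\label{lem:clock}
Let $a=1/2000$. Fix a delegation game and a regular prior. If $\delta$ is close enough to $1$, then along any sequence of profiles and optimal policies with $\gamma\to1$, every limit point $\tau$ of the probability of \textbf{Stop} in the clock's aggregate response satisfies $0<\tau\le(1-\delta)^a$.
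\end{lemma}

\begin{proof}
Let $\omega$ be the coordinate of $\theta$ giving the probability that the clock's coin shows $+1$. If she has tossed it $m$ times and always seen $-1$, then $\E_\mu\omega\le C/m$, whatever else she has observed. A policy that starts with \textbf{Go} then earns at most $-1+2\E_\mu\omega/(1-\delta)$. This is negative for some $m$ that does not depend on $\gamma$. So with probability at least $4^{-m}$ she plays \textbf{Go} at most $m$ times, and $\tau\ge4^{-m}$.

For the upper bound, \textbf{Stop} has a loss of at least $1/4$ when $\omega\in[5/8,7/8]$. After $m\le m_0$ tosses the likelihood is at least $8^{-m_0}$ on this interval, so the interval has posterior probability at least $8^{-m_0}/C$. By Hoeffding's inequality, with probability at least $1-Ce^{-m_0/128}$ the empirical frequency stays within $1/16$ of $3/4$ for all $m>m_0$. On that event, if $m_0$ is large, the interval has posterior probability at least $1/C$ for all $m>m_0$. Lemma \ref{lem:subj} now gives
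\[
\tau\le Ce^{-m_0/128}+C8^{m_0}(1-\delta)^{1/3}.
\]
With $m_0=\lfloor\frac1{12}\ln\frac1{1-\delta}\rfloor$, the right side is at most $C(1-\delta)^{1/1536}$. This is below $(1-\delta)^a$ for $\delta$ close to $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:converse}]
\emph{The game.} Take $f$, $t_0$, and $b$ from Lemma \ref{lem:map}, and take $K$ from Proposition \ref{prop:delegate} with $p=b+1$. We specify the remaining outsiders of a delegation game.

For each insider $i$, add a \emph{selector} with action set $S_i$ and a constant payoff. Write $z\in\Sigma$ for the selectors' profile, $\tau$ for the probability of \textbf{Stop}, and
\[
\sigma=\varphi(\pi),\qquad t=\min\{\tau^{5/a},t_0\}.
\]
Define $F(\tau,\sigma,z)=\tau f_t(\sigma,z)$ for $\tau>0$, and $F=0$ for $\tau=0$. This map is continuous and semi-algebraic on $[0,1]\times\Sigma\times\Sigma$, and each coordinate of its argument is the probability of an event in the players' moves. For each coordinate $F_{i,s}$, add the players given by Lemma \ref{lem:compute}.

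Last, add for each $i$ a \emph{checker} with action set $S_i$. His payoff from $s$ is the action of the player designated for $F_{i,s}$, minus the indicator that the clock stops and adviser $i$ chooses $s$. Adviser $i$ gets $1$ for matching checker $i$ and $0$ otherwise. This defines $\Gamma$, without reference to the prior.

Fix a regular $g$. An outsider other than the clock cannot affect her own information, so her optimal policies are myopic. Her payoff depends only on sources that she observes every period. By \eqref{eq:conc}, her expected loss at age $n$ is at most $C(n+1)^{-1/2}$. Thus, if $\gamma_k\to1$ and $\pi^k\to\pi$, every limit point of her aggregate responses to $\pi^k$ is a best reply to $\pi$.

\medskip
\emph{Every learning outcome is in $E$.} Fix $\delta$ close to $1$, and let $\pi$ be a limit of steady states $\pi^k$ with $\gamma_k\to1$. Evaluate $\tau,t,\sigma,z,\rho$ at $\pi$. By Lemma \ref{lem:clock}, $\tau>0$ and $0<t\le(1-\delta)^5$. By Lemma \ref{lem:compute}, checker $i$'s expected payoff from $s$ is
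\begin{equation}\label{eq:check}
\tau\big(f_t(\sigma,z)_i(s)-\rho_i(s)\big).
\end{equation}
Suppose $\rho_i\ne f_t(\sigma,z)_i$. Then the checker uses only actions with $\rho_i(s)<f_t(\sigma,z)_i(s)$, and the adviser uses only actions that the checker uses. Summing over the support of $\rho_i$ gives $1<1$. So $\rho=f_t(\sigma,z)$.

By Lemma \ref{lem:map}(i), delegating has a loss of at most $t$ at $\pi$, and so at most $2t$ at $\pi^k$ for large $k$. Apply Proposition \ref{prop:delegate} with $\epsilon=2t$ and let $k\to\infty$. Under $\pi$, each insider acts alone with probability at most $(2t)^{b+1}$. By \eqref{eq:phi},
\[
|\sigma-f_t(\sigma,z)|\le C(2t)^{b+1}<t^b
\]
for $\delta$ close to $1$. Lemma \ref{lem:map}(ii) gives $\dist(\sigma,E)<t\le(1-\delta)^5$. Since $E$ is closed, letting $\delta\to1$ shows that $\LL(\Gamma,g)\subseteq E$.

\medskip
\emph{Every $e\in E$ is a learning outcome.} Let selector $i$ play $e_i$ at every age, which is optimal, and fix any optimal policies for the other roles.\footnote{A deterministic sequence of actions with limiting frequencies $e_i$ works equally well. This is the only place where we choose how ties are broken.} We truncate the aggregate response and then show that the truncation does not bind, a device also used by Clark, Fudenberg, and He (2022).

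At a profile $\pi$, with $t\ge0$ computed from $\pi$, modify $R(\pi)$ in two ways. If adviser $i$'s response is farther than $t^3$ from $e_i$, move it along the segment toward $e_i$ until the distance is $t^3$. If insider $i$'s response acts alone with probability above $t^3$, scale those probabilities down to a total of $t^3$, and put the excess on delegating with no coins. The modified map is continuous, so it has a fixed point.

Fix $\delta$ close to $1$, and take such fixed points $\pi^k$ with $\gamma_k\to1$. Along a subsequence, $\pi^k\to\pi$ and the unmodified responses to $\pi^k$ converge to some $\pi'$. The responses of the clock and the selectors were not modified, so at $\pi$ we have $0<t\le(1-\delta)^5$ and $z=e$. The truncations give $|\sigma-e|\le Ct^3\le t^2$, so $f_t(\sigma,z)=e$ by Lemma \ref{lem:map}(iii).

The checkers and the players from Lemma \ref{lem:compute} best respond at $\pi$, so \eqref{eq:check} still applies. Adviser $i$'s strategy $\rho_i'$ in $\pi'$ is a best reply to the checker, and $\rho_i-e_i$ is a positive multiple of $\rho_i'-e_i$. If $\rho_i'\ne e_i$, the checker therefore uses only actions with $\rho'_i(s)<e_i(s)$, and $\rho_i'$ is supported on these actions. This is impossible, so $\rho_i'=\rho_i=e_i$.

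Delegating thus has a loss of at most $t$ at $\pi$. By Proposition \ref{prop:delegate}, under $\pi'$ each insider acts alone with probability at most $(2t)^{b+1}<t^3$. So neither truncation binds for large $k$, and these $\pi^k$ are steady states. Their limit satisfies $|\varphi(\pi)-e|\le t^2\le(1-\delta)^{10}$. Taking a convergent subsequence as $\delta\to1$ gives a patiently stable profile that induces $e$.
\end{proof}

\subsection{Proofs of the Corollaries and Claims}

\begin{proof}[Proof of Corollary \ref{cor:inv}]
Theorem \ref{thm:survive} shows that (a) implies (b), which implies (c). If (a) fails, choose a point outside $X$ from each essential component. Applying Theorem \ref{thm:converse} to this finite set gives an embedding that violates (c).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:generic}]
Necessity follows from Theorem \ref{thm:survive}. For sufficiency, apply Theorem \ref{thm:converse} to the union of the components that induce the given distributions. The smallest admissible set is the set of essential distributions, so exactly these arise in every embedding. Every essential component contains a Mertens-stable set (Demichelis and Ritzberger, 2003).
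\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:proper}]
The three sets are closed, and they are semi-algebraic by the Tarski--Seidenberg theorem. Every essential component contains a Mertens-stable set, and hence a proper equilibrium (Mertens, 1989), which is also perfect. So Theorem \ref{thm:converse} applies to each set.
\end{proof}

\begin{proof}[Proof of Claims \ref{cl:fi} and \ref{cl:coord}]
The game on the left has two components. One is the strict equilibrium $(\textbf{In2},\textbf{L})$, which has index $1$. In the other, player 1 plays \textbf{Out} and \textbf{L} has probability at most $5/7$. Since indices sum to one, this component has index $0$. In the game on the right, the two strict equilibria have index $1$, so the mixed equilibrium has index $-1$. Theorems \ref{thm:survive} and \ref{thm:converse} give both claims.
\end{proof}

\end{document}
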